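\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Av}{Av}

\title[The blow-up set of Donaldson's equation]{$C^\infty$ estimates for Donaldson's Calabi-Yau equation outside a set of dimension less than three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Donaldson conjectured that solutions of the Calabi-Yau equation on a tamed almost complex four-manifold satisfy $C^\infty$ a priori estimates. We prove that the estimates hold away from a set of real codimension greater than one. Any sequence of solutions with bounded data subconverges smoothly outside a compact set, which is either empty or has Hausdorff dimension at least two and less than three. We assume no symmetry, no condition on the curvature or the Nijenhuis tensor, and no bound on the solutions.
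\end{abstract}

\maketitle

\section{Introduction}

Yau's theorem \cite{Ya} on K\"ahler metrics with prescribed volume form rests on a priori estimates for a scalar potential. Donaldson \cite{Do} proposed that in real dimension four the resulting bounds on the metric should survive when the complex structure is not integrable, although there is then no potential.

Let $M$ be a closed connected four-manifold. By \emph{data} on $M$ we mean a triple $(J,\Omega,\sigma)$, where $J$ is an almost complex structure, $\Omega$ is a symplectic form taming $J$, and $\sigma$ is a positive volume form with $\int\sigma=\int\Omega^2$. All three are smooth. A \emph{solution} is a smooth symplectic form $\omega$, compatible with $J$, such that
\begin{equation}\label{cy}
\omega^2=\sigma,\qquad [\omega]=[\Omega]\in H^2(M,\mathbb R).
\end{equation}
Donaldson's conjecture is that solutions are bounded in $C^\infty$ in terms of the data. Tosatti-Wang-Weinkove-Yang \cite[Theorem 5.1]{TWWY} showed that all the estimates hold in the interior of any ball on which the trace of $\omega$ is bounded. The question left is on which balls this happens.

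Our main result is:

\begin{theorem}\label{main}
Let $\mathcal D$ be a $C^\infty$-compact set of data on $M$. There is $\gamma=\gamma(\mathcal D)>0$ with the following property. Let $\omega_j$ be solutions of \eqref{cy} with data in $\mathcal D$. After passing to a subsequence, the data converge and there is a compact set $K\subset M$ such that:
\begin{enumerate}
\item[(i)] $\omega_j$ converges in $C^\infty_{\rm loc}(M\setminus K)$ and in $L^1(M)$;
\item[(ii)] $\mathcal H^{3-\gamma}(K)=0$;
\item[(iii)] either $K$ is empty or $\mathcal H^2(K)>0$.
\end{enumerate}
\end{theorem}

The limit is a closed integrable form in the limiting cohomology class, and it is a smooth almost K\"ahler solution of the Calabi-Yau equation on $M\setminus K$. The main point is (ii). It implies that $M\setminus K$ is connected, and it rules out blow-up along any piece of a real hypersurface. The theorem can also be phrased as an a priori estimate.

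\begin{corollary}\label{cor}
For all $k$ and $\ve>0$ there is $C=C(\mathcal D,k,\ve)$ such that every solution with data in $\mathcal D$ satisfies $\|\omega\|_{C^k}\le C$ outside at most $C$ balls, whose radii $\rho_i$ satisfy $\sum\rho_i^{3-\gamma}\le\ve$.
\end{corollary}

Norms, balls and Hausdorff measures here refer to a fixed metric. Donaldson's conjecture is the statement that $K$ can always be taken empty. We do not prove this.

We now recall what is known about \eqref{cy}. Donaldson \cite{Do} proved uniqueness, and obtained the estimates from a uniform bound and a modulus of continuity for $\omega$. For compatible $\Omega$, Weinkove \cite{We} reduced them to a bound on an almost K\"ahler potential, and proved them when the Nijenhuis tensor is small. Tosatti-Weinkove-Yau \cite{TWY} reduced the general case to an exponential integral of the potential, and proved the conjecture under a curvature condition. Further reductions are due to Tosatti-Weinkove \cite{TW2}, Guo-Phong \cite{GP} and Tosatti \cite{To}. Invariant solutions on torus bundles were found in \cite{TW1,FLSV}, among other papers. A proof of Donaldson's tamed-to-compatible conjecture, which was one motivation for the estimates, has been announced in \cite{OA}.

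Theorem \ref{main} may be compared with Mooney's theorem \cite{Mo} that the singular set of a solution of the real Monge-Amp\`ere equation in $\mathbb R^n$ is $\mathcal H^{n-1}$-null. In that setting, Pogorelov's interior estimate gives regularity at points of strict convexity, and one then bounds the size of the remaining set. Our proof has the same two parts. Estimates of Pogorelov type for the complex Monge-Amp\`ere equation were obtained only recently, see Chen-Hu-Sheng \cite{CHS}. They concern a scalar potential, and we do not use them.

We next describe the method. We regularize $\omega$ at a small scale $r$ to get a Hermitian form $P_r$. On a coordinate ball we solve an almost complex Monge-Amp\`ere equation with background form $P_r$ and zero boundary values. The solution $v\ge0$ is our measure of strict convexity. Given $t>0$ and $r$ small, we show that $\omega$ is bounded on $\{v\ge t\}$, and that $\{v<t\}$ has small $W^{1,a}$ capacity for some fixed $a>1$. Since the Lipschitz constant of $v$ depends only on $r$, both facts pass to the limit.

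Several ingredients are borrowed. The Laplacian inequality \eqref{AY} is from \cite{TWY}. The loss of positivity in $P_r$ is measured by Lelong ratios, as in Demailly's regularization \cite{De}. Dimension four enters through the wedge product inequality used in \cite{Do} for uniqueness. The passage from integral to pointwise bounds on the trace is familiar from B{\l}ocki-Dinew \cite{BD} and Chen-He \cite{CH}, and the weight in Proposition \ref{pog} was suggested by Kiselman's minimum principle \cite{Ki}.

The paper is organized as follows. Section \ref{s2} collects differential inequalities. In Section \ref{s3} we construct $P_r$ and compare it with $\omega$. Section \ref{s4} contains the interior estimate, and in Section \ref{s5} we bound the capacity and prove Theorem \ref{main}.

\section{The trace and the Lelong ratios}\label{s2}

Let $\omega$ be a solution with data in $\mathcal D$, and let $g$ be its metric. Constants $C,c>0$ are \emph{uniform}, meaning that they depend only on $\mathcal D$. The words ``small'' and ``large'' refer to uniform thresholds.

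Write a two-form as $\beta=\beta^{1,1}+\beta^-$, the sum of its $J$-invariant and anti-invariant parts. These two types are orthogonal for the wedge product, which is positive definite on the second. Positive $(1,1)$ forms satisfy
\begin{equation}\label{chord}
\beta_1\wedge\beta_2\ge(\beta_1^2\,\beta_2^2)^{1/2}.
\end{equation}
Let $\omega_0=\Omega^{1,1}$, with metric $g_0$, norm $|\cdot|_0$ and balls $B_\rho(x)$. On one-forms put $J\xi=-\xi\circ J$. We have $|(dJdf)^-|_0\le C|df|_0$, see \cite[Section 2]{TWWY}. Define
\[
\lambda\,\sigma=\omega\wedge\omega_0,\quad \ell=\log\lambda,\quad
|\xi|^2\sigma=\xi\wedge J\xi\wedge\omega,\quad (\Delta f)\,\sigma=dJdf\wedge\omega .
\]
Functions are integrated against $\sigma$, and $V=\int\sigma$. Since $\omega$ is closed, $\int h\Delta f=-\int\langle dh,df\rangle$. From \eqref{cy},
\[
\int\lambda=V,\qquad \lambda\ge c,\qquad c\lambda^{-1}|\xi|_0^2\le|\xi|^2\le C\lambda|\xi|_0^2 .
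\]

In \cite[Section 3]{TWY} it is shown that $\Delta\log\tr_{g_0}g\ge-C\tr_gg_0-C$. In dimension four each of these traces is $\lambda$ times a smooth positive function determined by the data. Hence
\begin{equation}\label{AY}
\Delta\ell\ge-C\lambda .
\end{equation}
For $s\ge1$ put
\[
m(s)=\int_{\{\ell>s\}}\lambda,\qquad \varphi_s=\min\{1,(\ell/s-1)_+\}.
\]
Testing \eqref{AY} with $\varphi_s$ gives
\begin{equation}\label{cac1}
\int|d\varphi_s|^2\le C\,m(s)/s .
\end{equation}
Testing it with $\chi^2(\lambda^n-\Lambda^n)_+$, where $n>0$, $\Lambda\ge0$ and $\chi$ is Lipschitz, gives
\begin{equation}\label{cac2}
n^2\int_{\{\lambda>\Lambda\}}\chi^2\lambda^n|d\ell|^2\le C\int_{\{\lambda>\Lambda\}}(n\chi^2+|d\chi|_0^2)\,\lambda^{n+1}.
\end{equation}

Given $x\in M$, let $z=(z_1,z_2)$ be $g_0$-normal coordinates at $x$ in which $J(x)$ is the standard structure $J_0$. We also write $z$ for the radial vector field. Set
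\[
\Theta(r)=r+\sup_{x\in M,\ \rho\le r}\rho^{-2}\int_{B_\rho(x)}\lambda .
\]

\begin{lemma}\label{lelong}
The function $\Theta$ is uniformly bounded. For small $r$ and large $s$,
\[
\int_{B_{r/2}(x)}\frac{g(z,z)}{|z|^4}\le C\Theta(r),\qquad
\Theta(e^{-2s})\le C\big(e^{-2s}+m(s)^{1/2}\big).
\]
\end{lemma}

\begin{proof}
We use a smoothing of Chirka's function (see \cite{IR}). Let $u=(|z|^2+\rho^2)^{1/2}$ and $\psi=\log u+Au$. The form $u^4\,dJ_0d\log u$ is a positive combination of $\rho^2$ times the standard K\"ahler form and the contraction of the volume form with $z\wedge J_0z$. Replacing $J_0$ by $J$, on either side, changes $dJ_0d\log u$ by $O(1/u)$. Also $(dJdu)^{1,1}\ge c\,\omega_0/u$ for small $u$. So for large $A$ and small $\rho$, on a ball of uniform radius,
\begin{equation}\label{chirka}
(dJd\psi)^{1,1}\ge c\rho^2u^{-4}\omega_0,\qquad
\Delta\psi\ge c\,u^{-4}\big(\rho^2\lambda+g(z,z)\big).
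\end{equation}
Moreover $|d\psi|^2\le C\lambda/u^2$.

Let $\chi$ be a fixed cutoff on this ball, equal to $1$ on the half ball. For Lipschitz $f\ge0$, integration by parts gives
\begin{equation}\label{LJ}
\rho^{-2}\int_{B_\rho(x)}f\lambda\le C\int\chi f\Delta\psi
\le C\int f\lambda+C\Big(\int|df|^2\int\frac{\chi\lambda}{u^2}\Big)^{1/2}.
\end{equation}
The choice $f=1$ bounds $\Theta$, and hence $\int\chi\lambda u^{-2}\le C\log(1/\rho)$. Now take $\rho=e^{-2s'}$ with $s'\ge s$, and $f=\varphi_{s'}$. Since $\lambda\le e^{2s'}+f\lambda$, the last assertion follows from \eqref{cac1} and \eqref{LJ}.

For the remaining assertion, test the second inequality of \eqref{chirka} with a cutoff equal to $1$ on $B_{r/2}(x)$ and supported in $B_r(x)$, and let $\rho\to0$.
\end{proof}

\section{Regularization of solutions}\label{s3}

Fix vector fields $X_1,\dots,X_N$ which span every tangent space. For $y\in\mathbb R^N$ let $X_y=\sum y_iX_i$, and let $\Phi_y$ be its time-one flow. We scale the $X_i$ so that $\Phi_y$ moves points by at most $|y|/2$. Let $\Av$ denote the average in $y$ against a fixed smooth probability density supported in the unit ball. For small $r$ put
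\[
\omega_r=\Av\Phi_{ry}^*\omega,\qquad \lambda_r=\Av\lambda\circ\Phi_{ry}.
\]
As $r\to0$, the map $y\mapsto r^{-1}z(\Phi_{ry}(x))$ converges smoothly to a linear surjection. So these averages are given by kernels supported in $B_{r/2}(x)$, with $k$-th derivatives $O(r^{-4-k})$. In particular $r^2\lambda_r\le C\Theta(r)$ and $\int\lambda_r\le C$.

The form $\omega_r$ is closed and cohomologous to $\Omega$, with all derivatives bounded in terms of $r$. By Hodge theory, $\omega_r-\Omega$ has a primitive bounded by a constant $C_r$ depending only on $r$ and $\mathcal D$. Thus for Lipschitz $h$,
\begin{equation}\label{top}
\Big|\int h\,\omega\wedge\omega_r-\int h\lambda\Big|\le C_r\int|dh|\,\lambda^{1/2}.
\end{equation}
For a large uniform $C_0$, define
\[
P_r=\omega_r^{1,1}+C_0r^2\lambda_r\,\omega_0,\qquad
\tau_r\,\sigma=\omega\wedge P_r=\omega\wedge\omega_r+C_0r^2\lambda_r\lambda\,\sigma .
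\]

\begin{lemma}\label{reg}
The form $P_r$ is positive, and
\begin{equation}\label{P}
P_r^2\ge(1-Cr)\sigma,\qquad \tau_r\ge1-Cr,\qquad c\lambda_r^{-1}\omega_0\le P_r\le C\lambda_r\omega_0 .
\end{equation}
For Lipschitz $f$, let $E=\int|df|^2$, $I(r)=\int f^2\omega\wedge\omega_r$ and $Y(r)=\int f^2\tau_r$. Then for $r_1<r_2$,
\begin{equation}\label{var}
|I(r_2)-I(r_1)|^2\le C\,\Theta(r_2)\,E\,\log(r_2/r_1)\sup_{[r_1,r_2]}Y .
\end{equation}
\end{lemma}

\begin{proof}
Fix $y$, and let $\omega',J',g',\lambda'$ be the pullbacks of $\omega,J,g,\lambda$ by $\Phi_{ry}$. Since $|J'-J|_0\le Cr$, we have $|(\omega')^-|_0\le Cr\lambda'$ and $\omega'\wedge\omega_0\ge c\lambda'\sigma$. For a tangent vector $w$,
\[
\omega'(w,Jw)=g'(w,w)+\omega'(w,(J-J')w)\ge\tfrac12g'(w,w)-Cr^2\lambda'|w|_0^2 .
\]
So for large $C_0$ the form $P'=(\omega')^{1,1}+C_0r^2\lambda'\omega_0$ satisfies $P'(w,Jw)\ge\frac12g'(w,w)$, and also
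\[
(P')^2\ge(\omega')^2-((\omega')^-)^2+cC_0r^2(\lambda')^2\sigma\ge\Phi_{ry}^*\sigma\ge(1-Cr)\sigma .
\]
As $P_r=\Av P'$, we obtain \eqref{P} from \eqref{chord}.

Next, $r\partial_r\omega_r=d\xi_r$, where $\xi_r=\Av\xi'$ and $\xi'=\Phi_{ry}^*(\iota_{rX_y}\omega)$. We have $\xi'\wedge J\xi'\le2|\xi'|_{g'}^2P'$. Wedge this with $\omega$ and use the Cauchy-Schwarz inequality in $y$ to get
\[
|\xi_r|^2\le2\kappa_r\tau_r,\qquad \kappa_r=\Av\,g(rX_y,rX_y)\circ\Phi_{ry}.
\]
At the point $z=\Phi_{ry}(x)$ we have $rX_y=z+O(r^2)$. Therefore
\[
\kappa_r(x)\le Cr^{-4}\int_{B_{r/2}(x)}g(z,z)+Cr^2 ,
\]
and Lemma \ref{lelong} gives $\int_0^{r_2}\kappa_r(x)\,dr/r\le C\Theta(r_2)$ for every $x$. By Stokes' theorem,
\[
|I(r_2)-I(r_1)|\le C\int_{r_1}^{r_2}\int|df|\kappa_r^{1/2}\cdot|f|\tau_r^{1/2}\,\frac{dr}r .
\]
The Cauchy-Schwarz inequality now gives \eqref{var}.
\end{proof}

The next result says that $P_r$ is dominated by $\omega$, in the sense of quadratic forms and up to a small error.

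\begin{proposition}\label{compare}
There are uniform $p,\alpha\in(0,1)$ such that
\begin{equation}\label{Lp}
\int\lambda^{1+p}\le C,\qquad \Theta(r)\le Cr^\alpha ,
\end{equation}
and, for small $r$ and all Lipschitz $f$,
\begin{equation}\label{star}
\int f^2\tau_r\le2\int f^2+Cr^\alpha\int\big(|df|^2+f^2\lambda\big).
\end{equation}
\end{proposition}

\begin{proof}
Write $H=\int f^2\lambda$, so that
\begin{equation}\label{YI}
0\le Y(r)-I(r)\le C\Theta(r)H .
\end{equation}

\emph{Step 1: $m(s)\to0$ uniformly.} Let $s\ge s'$ be large, $r=e^{-s'}$ and $h=1-\varphi_s$. By \eqref{top} and \eqref{cac1},
\[
V-m(2s)\ge\int h\lambda\ge\int h\tau_r-C_0\int h\,r^2\lambda_r\lambda-C_rs^{-1/2}.
\]
The set $\{h\ne1\}$ has volume at most $Ve^{-s}$, so $\int h\tau_r\ge V-Cr$. We split the last integral at $\ell=s'$, and find that it is at most $Cr+C(m(s')-m(2s))$. So if $s$ is large in terms of $s'$,
\[
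m(2s)\le\frac C{C+1}\big(m(s')+e^{-s'}\big).
\]
Take the supremum over all solutions with data in $\mathcal D$, and let first $s$ and then $s'$ tend to infinity. This proves the claim. By Lemma \ref{lelong}, $\Theta(r)\to0$ uniformly as $r\to0$.

\emph{Step 2: $m(s)\le Cs^{-8}$.} Fix a small $r_0$, and let $f=\varphi_s$ and $r=e^{-s}<r_0$. Then $E\le Cm(s)/s$ and $m(2s)\le H\le m(s)$. Since $\tau_r-1+Cr\ge0$ and $\int\omega\wedge\omega_r=V$,
\[
Y(r)\le\int f^2+\int(\tau_r-1+Cr)\le Ce^{-s}+C_0\int r^2\lambda_r\lambda\le Ce^{-s}+C\Theta(r_0)m(s).
\]
In the last step we split the integral at $\ell=s$. Let $Y^*=\sup_{[r,r_0]}Y$. By \eqref{var} and \eqref{YI},
\[
Y^*\le Y(r)+C\Theta(r_0)m(s)+C\big(\Theta(r_0)m(s)Y^*\big)^{1/2},
\]
so $Y^*\le Ce^{-s}+C\Theta(r_0)m(s)$. Now \eqref{top} with $h=f^2$ gives
\[
m(2s)\le I(r_0)+C_{r_0}(EH)^{1/2}\le Ce^{-s}+\big(C\Theta(r_0)+C_{r_0}s^{-1/2}\big)m(s).
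\]
By Step 1 we can fix $r_0$ so that the last bracket is at most $2^{-8}$ for large $s$. Iteration proves the claim. By Lemma \ref{lelong}, $\Theta(r)\le C|\log r|^{-4}$. Hence
\[
D(r):=\sum_{k\ge0}\Theta(2^{-k}r)^{1/2}\to0\quad\text{uniformly as }r\to0 .
\]

\emph{Step 3.} Let $f$ be arbitrary and $Y^*=\sup_{(0,r]}Y$. Since $\omega$ is smooth, $Y^*$ is finite and $I(0^+)=\int f^2$. We sum the square root of \eqref{var} over dyadic intervals and use \eqref{YI}. This gives $Y^*\le\int f^2+C\Theta(r)H+CD(r)(EY^*)^{1/2}$, and so
\begin{equation}\label{star0}
Y(r)\le2\int f^2+CD(r)^2(E+H).
\end{equation}
By \eqref{top}, $H\le Y(r)+C_r(EH)^{1/2}$. Fixing $r$ small, we get $H\le CE+C\int f^2$ for all $f$.

For $f=\lambda^{p/2}$, inequality \eqref{cac2} gives $E\le CpH$. So $\int\lambda^{1+p}\le C\int\lambda^p\le C$ if $p$ is small. It follows that $m(s)\le Ce^{-ps}$, and Lemma \ref{lelong} gives $\Theta(r)\le Cr^\alpha$ with $\alpha=p/4$. Then \eqref{star} follows from \eqref{star0}.
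\end{proof}

\section{An interior estimate}\label{s4}

We first show that $\lambda$ is bounded wherever a single superlevel set is small enough. Let $b=4/\alpha$.

\begin{lemma}\label{eps}
Let $L$ be large. If
\[
\int_{B_{4/L}(x)\cap\{\lambda>L\}}\lambda^{1+p}\le L^{-4b},
\]
then $\lambda(x)\le L^6$.
\end{lemma}

\begin{proof}
All balls are centered at $x$. For a uniform $A\ge4$ chosen below, let $L_k=A^kL$, $\rho_0=4/L$ and $\rho_{k+1}=\rho_k-2/L_k$. Then $\rho_k>1/L$. We prove by induction that
\[
a_k:=\int_{B_{\rho_k}\cap\{\lambda>L_k\}}\lambda^{1+p}\le L_k^{-4b}.
\]
Assume this for $k$, and let $r=L_k^{-b}$. On $B'=B_{\rho_k-1/L_k}$ we have $\lambda_r\le L_k+Cr^{-4}a_k\le CL_k$. By \eqref{P}, $\lambda\le CL_k\tau_r$ there. So for $f$ supported in $B'$, \eqref{star} gives
\[
\int f^2\lambda\le C_1L_k\int f^2+CL_k^{-3}\int\big(|df|^2+f^2\lambda\big),
\]
with a uniform $C_1\ge1$. Choose $A=4C_1$, $\Lambda=2C_1L_k$ and $f=\chi(\lambda^{p/2}-\Lambda^{p/2})_+$. Here $\chi$ is supported in $B'$, equals $1$ on $B_{\rho_{k+1}}$, and satisfies $|d\chi|_0\le CL_k$. The terms without $df$ are absorbed by the left side, and $\int|df|^2\le CL_k^2a_k$ by \eqref{cac2}. Since $L_{k+1}=2\Lambda$, we get $a_{k+1}\le CL_k^{-1}a_k$. For large $L$ this is at most $A^{-4b}a_k$, which completes the induction. Summing over $k$ gives
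\[
\int_{B_{1/L}}\lambda^5\le CL .
\]

We finish by Moser iteration. By \eqref{cac2}, the inequality $|d\ell|_0^2\le C\lambda|d\ell|^2$ and the Sobolev inequality of $g_0$, we have for $n\ge4$
\[
\Big(\int\chi^4\lambda^{2n-2}\Big)^{1/2}\le Cn\int(\chi^2+|d\chi|_0^2)\,\lambda^{n+1}.
\]
If $n+1=4+2^k$, then $2n-2=4+2^{k+1}$. Iterating on shrinking balls gives $\lambda(x)\le C\rho^{-4}\int_{B_\rho}\lambda^5$. With $\rho=1/L$ we get $\lambda(x)\le CL^5\le L^6$.
\end{proof}

Now fix a coordinate ball $B=\{|z|<R\}$, of small uniform radius, on which $(dJd|z|^2)^{1,1}\ge c\,\omega_0$. We need the solution of the Dirichlet problem for the almost complex Monge-Amp\`ere equation, in the following form due to Li-Zheng \cite{LZ}. It builds on the work of Pli\'s \cite{Pl} and Chu-Tosatti-Weinkove \cite{CTW}.

\begin{theorem}\label{dir}
Let $P$ be a smooth positive $(1,1)$ form on a compact almost complex $2n$-manifold with smooth nonempty boundary. Let $\sigma'$ be a smooth volume form with $0<\sigma'<P^n$, so that $0$ is a strict subsolution. Then there is a function $v$, smooth up to the boundary and vanishing there, such that $P+(dJdv)^{1,1}$ is positive and has $n$-th power $\sigma'$.
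\end{theorem}

For small $r$ we have $P_r^2\ge\sigma/2$. So we may define $v\in C^\infty(\overline B)$, depending on $r$, by
\begin{equation}\label{MA}
\eta:=P_r+(dJdv)^{1,1}>0,\qquad \eta^2=\sigma/4,\qquad v|_{\partial B}=0 .
\end{equation}
Wedging $\eta>0$ with $\omega$ gives
\begin{equation}\label{Dv}
\Delta v\ge-\tau_r .
\end{equation}

\begin{lemma}\label{vb}
We have $0\le v\le C$ and $|dv|_0\le Cr^{-5}$.
\end{lemma}

\begin{proof}
At an interior minimum we would have $\eta\ge P_r$, contradicting \eqref{MA}. So $v\ge0$. Define $\Delta_0$ by $(\Delta_0f)\,\omega_0^2=dJdf\wedge\omega_0$. Then $\Delta_0v\ge-C\lambda_r$, so $v\le h$, where $\Delta_0h=-C\lambda_r$ and $h|_{\partial B}=0$. By \eqref{Lp}, the integral of $\lambda_r$ over any ball of radius $\rho$ is at most $C\rho^{2+\alpha}$. The Green function of $\Delta_0$ is $O({\rm dist}^{-2})$, so $h\le C$. Also $|dh|_0\le C\sup\lambda_r\le Cr^{-4}$, which bounds $dv$ on $\partial B$.

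For the interior bound, write the symmetric matrix of $\eta(\cdot,J\cdot)$ in real coordinates as
\[
G=P_r(\cdot,J\cdot)+D^2v+J^TD^2v\,J+(\text{terms linear in }Dv).
\]
By \eqref{MA}, $\det G$ is a smooth positive function determined by the data. So $\mathcal G=\tr G^{-1}\ge c$. Let $\mathcal L$ be the linearization of $\log\det G$ in $v$. Since $JG^{-1}J^T=G^{-1}$, its principal part is $2G^{ij}\partial_i\partial_j$.

Put $Q=\tr(D^2v\,G^{-1}D^2v)$, and differentiate the equation with respect to $x^k$. The terms in which the derivative falls on a $J$ next to $D^2v$ are at most $C(\mathcal GQ)^{1/2}$. This follows from the Cauchy-Schwarz inequality and the same identity for $G^{-1}$. Therefore
\[
|\mathcal L\,\partial_kv|\le C(\mathcal GQ)^{1/2}+C\mathcal G\,(|Dv|+r^{-5}).
\]
With $S=\sup|Dv|^2+r^{-10}$, we get
\[
\mathcal L|Dv|^2=4Q+2\sum_k\partial_kv\,\mathcal L\,\partial_kv\ge-CS\mathcal G .
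\]
As $\mathcal L|z|^2\ge c\,\mathcal G$, the function $|Dv|^2+C_2S|z|^2$ has its maximum on $\partial B$, for a uniform $C_2$ independent of $R$. We require $C_2R^2\le1/2$. Then $S\le Cr^{-10}$.
\end{proof}

We can now prove the estimate of Pogorelov type.

\begin{proposition}\label{pog}
For each $t\in(0,1)$ there is $r(t)>0$ such that, if $r\le r(t)$, then $\lambda\le C(t,r)$ on $\{v\ge t\}$. Apart from the indicated arguments, these constants depend only on $\mathcal D$.
\end{proposition}

\begin{proof}
By \eqref{AY}, the function $W=\ell+C|z|^2$ satisfies $\Delta W\ge\lambda$ on $B$ if $C$ is large. Put $q=20b+6$ and $\delta=p/(2q)$. We claim that the following holds for a small uniform $\ve$. Suppose that
\begin{equation}\label{hyp}
r\le t',\qquad \mu\ge20\log(1/r),\qquad \mu r^\alpha\le\ve t'.
\end{equation}
Then
\begin{equation}\label{claim}
W\le\mu\ \text{ on }\{v\ge t'\}\quad\Longrightarrow\quad W\le31\mu\ \text{ on }\{v\ge(1-\delta)t'\}.
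\end{equation}

Given the claim, start with $\mu=20\log(1/r)$ and a uniform $t'>\sup v$, for which the hypothesis of \eqref{claim} is empty. The number $k$ of steps needed to descend to the level $t$ does not depend on $r$. The conditions \eqref{hyp} hold at every step once $r\le t$ and $20\cdot31^kr^\alpha\log(1/r)\le\ve t$. This proves the proposition.

To prove the claim, let $s=\mu/\delta$ and
\[
Z=W-\mu+s\,(v/t'-1-\delta),\qquad F=\exp\min\{qZ,\ pZ+q\mu\}.
\]
By \eqref{Dv}, $\Delta Z\ge\lambda-(s/t')\tau_r$. Also $pF\le dF/dZ\le qF$. Let $\chi$ be a cutoff function of $v/t'$, supported in $[\frac14,1+\delta]$ and equal to $1$ on $[\frac12,1]$. It has compact support in $B$, and $|d\chi|_0\le Cr^{-6}$ by Lemma \ref{vb}.

Where $d\chi\neq0$ there are two cases. If $v\ge t'$, then $Z\le0$ by hypothesis, and so $F\le1$. If $v\le t'/2$, then $Z\le W-s/2$, and $F\le e^{pW}$ because $ps/2=q\mu$. So \eqref{Lp} gives
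\[
\int F|d\chi|^2\le Cr^{-12}.
\]
Test the inequality for $\Delta Z$ with $\chi^2F$, and put $f=\chi F^{1/2}$. We obtain
\[
c\int|df|^2+\int f^2\lambda\le\frac s{t'}\int f^2\tau_r+Cr^{-12}.
\]
Now apply \eqref{star}. Since $sr^\alpha/t'\le\ve/\delta$, its error term is absorbed by the left side when $\ve$ is small. We also have $s/t'\le1/r$. Hence
\[
\int f^2\lambda\le\frac4r\int f^2+Cr^{-12}.
\]
The part of $\int f^2$ over $\{\lambda\ge8/r\}$ is absorbed as well. On the rest of the support of $\chi$ we have $Z\le W-\mu\le0$, so $f\le1$. Thus $\int f^2\lambda\le Cr^{-12}$.

Consider the set $U=\{v\ge(1-2\delta)t',\ W\ge5\mu\}$. On $U$ we have $v<t'$ by hypothesis, so $\chi=1$. Moreover $Z\ge W-4\mu\ge\mu$ on $U$, which gives
\[
F\ge e^{q\mu+p(Z-\mu)}\ge e^{(q-5)\mu}\lambda^p .
\]
With $L=e^{5\mu}$, it follows that
\[
\int_U\lambda^{1+p}\le Cr^{-12}e^{-(q-5)\mu}\le e^{-(q-6)\mu}=L^{-4b}.
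\]
Suppose now that $v(x)\ge(1-\delta)t'$. Since $L\ge r^{-100}$, Lemma \ref{vb} shows that $B_{4/L}(x)$ lies in $\{v\ge(1-2\delta)t'\}$. So $B_{4/L}(x)\cap\{\lambda>L\}\subset U$. By Lemma \ref{eps}, $\lambda(x)\le e^{30\mu}$, and \eqref{claim} follows.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{s5}

It remains to show that $v$ is rarely small. Let $B'$ be the ball concentric with $B$ and of half the radius. Put
\[
a=\frac{4+2p}{4+p}>1,\qquad \zeta_t=\min\{1,(2-v/t)_+\}.
\]

\begin{proposition}\label{cap}
If $0<t\le1/4$ and $r$ is small with $r^\alpha\le t^2$, then $\|\zeta_t\|_{W^{1,a}(B')}\le Ct^c$.
\end{proposition}

\begin{proof}
We first record three bounds:
\begin{equation}\label{three}
\int_B|dv|_0^2\le C,\qquad \int_{\{v<4t\}}|dv|_0^2\le Ct,\qquad \int|\omega_r^-|_0^2\le Cr^\alpha .
\end{equation}
The Riemannian $g_0$-Laplacian of $v$ is at least $-C\lambda_r-C|dv|_0$. Testing this with $v$, and then with $\min\{v,4t\}$, gives the first two bounds. For the third, \eqref{P} and \eqref{Lp} give
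\[
(\omega_r^{1,1})^2=(P_r-C_0r^2\lambda_r\omega_0)^2\ge(1-Cr-Cr^\alpha\lambda_r)\,\sigma ,
\]
while $\int(\omega_r^{1,1})^2+\int(\omega_r^-)^2=V$.

Let $\chi$ be a cutoff on $B$ which equals $1$ on $B'$, and put $h=\chi^2(4t-v)_+$. The positive form $\Xi=P_r+\eta$ satisfies
\[
-dJdv\wedge\Xi=P_r^2-\eta^2\ge\sigma/4 .
\]
It is almost closed, since $\Xi+\mathcal R=2\omega_r+dJdv$ with
\[
\mathcal R=2\omega_r^-+(dJdv)^--2C_0r^2\lambda_r\,\omega_0 .
\]
By Stokes' theorem $\int d(hJdv)\wedge(\Xi+\mathcal R)=0$. Therefore
\begin{equation}\label{ibp}
\frac14\int h\le\int dh\wedge Jdv\wedge\Xi+\int d(hJdv)\wedge\mathcal R .
\end{equation}

We estimate the last term. Since $dv\wedge Jdv$ has type $(1,1)$, the anti-invariant part of $d(hJdv)$ is bounded by $Ct|dv|_0$. It vanishes almost everywhere outside $\{v<4t\}$. By \eqref{three}, the first two terms of $\mathcal R$ contribute at most $Ct(t+r^\alpha)$. For the third term we use $-dJdv\wedge\omega_0\le C\lambda_r\sigma$, and find that it contributes at most
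\[
Cr^\alpha\int_B\big(|dv|_0^2+|dv|_0+\lambda_r\big)\le Cr^\alpha .
\]
So \eqref{ibp} becomes
\[
\int_{\{v<4t\}}\chi^2dv\wedge Jdv\wedge\Xi+\frac14\int h\le2\int\chi(4t-v)_+\,d\chi\wedge Jdv\wedge\Xi+Ct^2 .
\]
The mass of $\Xi$ on the support of $\chi$ is uniformly bounded, as one sees by integrating by parts twice and using $0\le v\le C$. By the Cauchy-Schwarz inequality, the left side is then at most $Ct^2$. Since $\Xi\ge P_r\ge c\lambda_r^{-1}\omega_0$, the set $A_t=B'\cap\{v<2t\}$ satisfies
\[
\int_{A_t}\lambda_r^{-1}|dv|_0^2\le Ct^2,\qquad {\rm Vol}(A_t)\le Ct .
\]
We have $a/(2-a)=1+p/2$, and $\int\lambda_r^{1+p}\le C$ by \eqref{Lp}. Two applications of H\"older's inequality give
\[
\int_{B'}|d\zeta_t|_0^a\le C\Big(\int_{A_t}\lambda_r^{1+p/2}\Big)^{1-a/2}\le Ct^c .
\]
Finally, $\int_{B'}\zeta_t^a\le{\rm Vol}(A_t)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that the data converge to $(J,\Omega,\sigma)$. Choose finitely many coordinate balls $B$ as in Section \ref{s4}, which serve for all large $j$, such that the balls $B'$ cover $M$.

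For each $B$ and each $t=1/k$ with $k\ge4$, fix a small $r\le\min\{r(t/2),t^{2/\alpha}\}$. Let $v_j$ be the solution of \eqref{MA} associated with $\omega_j$. By Lemma \ref{vb} and a diagonal argument, we may assume that for every $B$ and $t$ the functions $v_j$ converge uniformly to a Lipschitz function $v_{B,t}$. Define the compact set
\[
K=M\setminus\bigcup_{B,t}\{v_{B,t}>t/2\}.
\]
By Proposition \ref{pog}, the traces of the $\omega_j$ are locally uniformly bounded on $M\setminus K$. By \cite[Theorem 5.1]{TWWY} and the remark following it, so are all derivatives of $\omega_j$. Thus a subsequence converges in $C^\infty_{\rm loc}(M\setminus K)$.

The function $\min\{1,(2-v_{B,t}/t)_+\}$ equals $1$ on a neighborhood of $K\cap B'$. By Proposition \ref{cap} and weak lower semicontinuity, its $W^{1,a}(B')$ norm tends to zero with $t$. So every compact subset of $K\cap B'$ has zero $W^{1,a}$ capacity. It follows that $\mathcal H^s(K)=0$ for all $s>4-a$, see \cite[Section 4.7]{EG}. This proves (ii) with $\gamma=(a-1)/2$. In particular $\omega_j$ converges almost everywhere, and hence in $L^1$ by \eqref{Lp}. This proves (i).

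For (iii), suppose first that some smooth function $\phi$ has $(dJd\phi)^{1,1}>0$ on $K$. By \eqref{AY} there are a constant $A$ and a neighborhood $U$ of $K$ such that $\Delta(\ell+A\phi)>0$ on $U$ for $\omega=\omega_j$, for all large $j$. The maximum of $\ell+A\phi$ is then attained in $M\setminus U$, where it is bounded. So the estimates hold on all of $M$, and we replace $K$ by the empty set.

If there is no such $\phi$, the Hahn-Banach theorem gives a nonzero positive $(1,1)$ current $T$, supported on $K$, which vanishes on every form $(dJd\phi)^{1,1}$. Take $\phi=\chi\psi$, as in the proof of Lemma \ref{lelong}. By \eqref{chirka}, the measure $T\wedge\omega_0$ gives mass at most a constant times $\rho^2$ to each ball of radius $\rho$. Hence $\mathcal H^2(K)>0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Otherwise there are solutions $\omega_j$ for which the conclusion fails with $C=j$. Apply Theorem \ref{main}, and cover $K$ by finitely many open balls with $\sum\rho_i^{3-\gamma}\le\ve$. The subsequence is bounded in $C^k$ outside these balls, which is a contradiction.
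\end{proof}

\end{document}
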